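\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\dbar}{\overline{\partial}}
\newcommand{\hh}{\widehat{h}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\im}{\operatorname{im}}

\title{Morse inequalities for cohesive modules and their converse on projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Morse inequalities bound the asymptotic cohomology of a line bundle by curvature integrals or by intersection numbers. The converse problem is to recover asymptotic cohomology from such bounds. We solve this problem on projective manifolds, in every degree and every dimension, when powers of the line bundle may be replaced by cohesive modules built from line bundles. We prove Morse inequalities for these modules, and we construct modules for which all the inequalities are asymptotically equalities. As an application, we obtain a Fujita type approximation for higher cohomology.
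\end{abstract}

\section{Introduction}

Let $X$ be a connected complex projective manifold of dimension $n\geq 1$, and let $L$ be a line bundle on $X$. In \cite{Kur}, K\"uronya introduced the \emph{asymptotic cohomology}
\begin{equation}
\hh^q(L)=\limsup_{m\to\infty}\frac{n!}{m^n}\,h^q(X,L^m).
\end{equation}
For a Hermitian metric $h$ on $L$, let $X(L,h,q)$ be the set on which the curvature is nondegenerate with exactly $q$ negative eigenvalues. Demailly's \emph{holomorphic Morse inequalities} \cite{Dem85} give
\begin{equation}\label{eq: Demailly}
\hh^q(L)\leq \int_{X(L,h,q)}|c_1(L,h)^n|.
\end{equation}
Their algebraic form, for which we refer to Trapani \cite{Tra} and Angelini \cite{Ang}, says that
\begin{equation}\label{eq: Angelini}
\hh^q(L)\leq\binom nq F^{n-q}\cdot G^q
\end{equation}
whenever $L=F-G$ with $F$ and $G$ nef.

In \cite{Dem10} and \cite{Dem11}, Demailly raised the \emph{converse problem}: is small asymptotic cohomology in degree $q$ always explained by a small Morse integral of index $q$? This would be an asymptotic converse to the Andreotti--Grauert vanishing theorem. He showed that the infimum of \eqref{eq: Demailly} over all metrics equals $\hh^q(L)$ for $q=0$, hence for $q=n$, and for all $q$ on surfaces. The proof relies on Fujita's approximation theorem \cite{Fuj}, which describes almost all sections of $L^m$ by means of an ample line bundle. That theorem says nothing about the intermediate degrees.

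We prove a converse in all degrees by letting the resolution vary as well as the metric. A \emph{cohesive module} \cite{Blo} is a graded smooth vector bundle with a flat $\dbar$-superconnection. We call a cohesive module $\E$ \emph{elementary} if it is an iterated extension of shifted line bundles $N_i[-d_i]$. Writing $N_i=F_i-G_i$ with $F_i$ and $G_i$ nef, we define its \emph{Morse numbers} $M_q(\E)$ by
\begin{equation}
\sum_qM_q(\E)\,t^q=\sum_i t^{d_i}(F_i+tG_i)^n.
\end{equation}
We call $\E$ \emph{definite} if each $N_i$ has a metric $h_i$ of positive or negative curvature, and $G_i=0$ or $F_i=0$ accordingly. The Morse numbers are then Morse integrals:
\begin{equation}\label{eq: Morse integral}
M_q(\E)=\sum_i\int_{X(N_i,h_i,q-d_i)}|c_1(N_i,h_i)^n|.
\end{equation}
Finally, a \emph{truncated resolution} of $L^k$ is a morphism $\E\to L^k$ whose cone has cohomology sheaves only in degrees $\leq -n-2$.

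\begin{thm}\label{thm: main}
For every $0\leq q\leq n$ we have
\begin{align}
\hh^q(L)&=\inf_{k,\E}\ \frac{M_q(\E)}{k^n},\label{eq: main weak}\\
\sum_{j\geq q}(-1)^{j-q}\,\hh^j(L)&=\inf_{k,\E}\ \frac1{k^n}\sum_{j\geq q}(-1)^{j-q}M_j(\E),\label{eq: main strong}
\end{align}
where $k\geq1$ and $\E$ runs over the elementary truncated resolutions of $L^k$. Moreover, there are definite truncated resolutions $\E_k\to L^k$ such that
\begin{equation}\label{eq: main error}
\sum_{q\in\mathbb Z}\big|M_q(\E_k)-n!\,h^q(X,L^k)\big|=O(k^{n-1}\log k),
\end{equation}
and this single sequence approaches all the infima.
\end{thm}

In particular $\hh^q(L)=0$ if and only if powers of $L$ have definite truncated resolutions whose normalized Morse integral of index $q$ is arbitrarily small.

The theorem has two halves. The inequality ``$\leq$'' extends \eqref{eq: Angelini}, which is the case $\E=L$. It says that one resolution of one power of $L$ controls all large powers. Tensor powers of $\E$ have exponentially growing rank and cannot be used for this, so we use Frobenius pull-backs modulo large primes. For the inequality ``$\geq$'', we show that almost all of $H^q(X,L^k)$ is freely generated by suitable classes over spaces of sections of ample line bundles. These classes become the main constituents of $\E_k$. They also give a Fujita type approximation in every degree; see Corollary \ref{coro: Fujita}.

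We stress that the infimum is over resolutions. We do not decide Demailly's original question, in which only the metric on $L$ varies. For the algebraic inequalities \eqref{eq: Angelini}, rank one is certainly insufficient; see Example \ref{eg: rank one}.

This paper is organized as follows. Section \ref{section: review} recalls cohesive modules and defines their Morse polynomials. Section \ref{section: divisors} contains a uniform estimate for cohomology on divisors. Section \ref{section: inequalities} proves the Morse inequalities. Section \ref{section: generation} constructs the free generators of cohomology. Section \ref{section: converse} proves the converse and deduces Theorem \ref{thm: main}.

\subsection*{Related works}
In degree zero, Demailly's formula now holds for all real $(1,1)$-classes on compact K\"ahler manifolds, by the work of Tosatti \cite{Tos}; see also \cite[Corollary 0.5]{LMMQ}. Cadorel \cite{Cad} extends \eqref{eq: Angelini} in a different direction, by means of stratifications.

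Several of our tools come from earlier work. Arapura \cite{Ara} and Totaro \cite{Tot} use reduction modulo $p$ and Frobenius pull-backs to prove vanishing theorems; we use them to bound dimensions. Lemma \ref{lemma: rank one} is Angelini's argument \cite{Ang}, made uniform in $p$. Lemma \ref{lemma: linear algebra} combines a lemma of Flanders \cite{Fla} with a selection of generic generators, similar to that in Nenashev's work on Fr\"oberg's conjecture \cite{Nen}. Lemma \ref{lemma: diagonal} is Beilinson's method of resolving the diagonal \cite{Bei}.

\section{A review of cohesive modules and the Morse polynomial}\label{section: review}

\subsection{Poincar\'e polynomials}
Let $K$ be a bounded complex with coherent cohomology on a projective scheme over a field. We write $h^j(K)$ for the dimension of its $j$th hypercohomology group, and we put
$$
P(K)=\sum_jh^j(K)\,t^j,\qquad \|K\|=\sum_jh^j(K).
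$$

\begin{defi}
A \emph{Morse functional of degree} $q\in\mathbb Z$ is one of the two linear forms
$$
Q\mapsto Q_q,\qquad Q\mapsto Q_{\geq q}:=\sum_{j\geq q}(-1)^{j-q}Q_j
$$
on the space of real Laurent polynomials $Q=\sum_jQ_jt^j$.
\end{defi}

\begin{lemma}\label{lemma: functional}
Let $\varphi$ be a Morse functional.
\begin{enumerate}
\item For an exact triangle $K'\to K\to K''\to K'[1]$ we have
$$\varphi(P(K))\leq\varphi(P(K'))+\varphi(P(K'')).$$
\item Let $K$ be a perfect complex on a flat projective scheme over a noetherian domain. Then $\varphi(P(K_\eta))\leq\varphi(P(K_s))$, where $\eta$ is the generic point and $s$ is any point of the base.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $Q_q=Q_{\geq q}+Q_{\geq q+1}$, it suffices to treat $\varphi(Q)=Q_{\geq q}$. In Part 1, the right side minus the left side is the rank of the connecting map $H^{q-1}(K'')\to H^q(K')$ in hypercohomology.

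In Part 2, the cohomology of the fibers is computed by the fibers of a bounded complex $V^\bullet$ of finite projective modules. We have
$$
P(K_s)_{\geq q}=\sum_{j\geq q}(-1)^{j-q}\operatorname{rk}V^j-\operatorname{rk}(V^{q-1}_s\to V^q_s),
$$
and the last rank is largest at the generic point.
\end{proof}

\subsection{Elementary cohesive modules}
A cohesive module on $X$ is a pair $(E^\bullet,\mathbb A'')$. Here $E^\bullet$ is a graded smooth vector bundle of finite total rank. The operator $\mathbb A''$ acts on $\Omega^{0,\bullet}(X,E^\bullet)$, has total degree one and square zero, and satisfies the Leibniz rule with respect to $\dbar$.

\begin{thm}[{\cite[Theorem 4.3]{Blo}; see also \cite{BSW}}]\label{thm: Block}
Cohesive modules on a compact complex manifold $X$ form a pretriangulated dg-category. Its homotopy category is equivalent, as a triangulated category, to $D^b_{\mathrm{coh}}(X)$.
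\end{thm}

Since our $X$ is projective, we identify this category with the algebraic derived category $D^b(X)$ by GAGA.

\begin{defi}\label{defi: elementary}
An \emph{elementary} cohesive module $\E$ is a cohesive module of the form
$$
E^\bullet=\bigoplus_{i=1}^rN_i[-d_i],\qquad
\mathbb A''=\bigoplus_i\dbar_{N_i}+\sum_{i<j}b_{ij},
$$
where the $N_i$ are holomorphic line bundles and $b_{ij}\in\Omega^{0,1+d_j-d_i}(X,\Hom(N_j,N_i))$. As part of the data we choose, for each $i$, a nef $\mathbb Q$-divisor $G_i$ such that $F_i=N_i+G_i$ is nef. The $N_i[-d_i]$ are the \emph{constituents} of $\E$, and
\begin{equation}
M(\E)=\sum_qM_q(\E)\,t^q:=\sum_it^{d_i}(F_i+tG_i)^n
\end{equation}
is its \emph{Morse polynomial}.

We call $\E$ \emph{definite} if, for each $i$, either $N_i$ is ample and $G_i=0$, or $N_i^{-1}$ is ample and $F_i=0$.
\end{defi}

For definite $\E$, formula \eqref{eq: Morse integral} holds for any metrics of positive, respectively negative, curvature on the $N_i$.

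The first $i$ summands of $\E$ form a submodule $\E_{\leq i}$, and there are exact triangles
\begin{equation}\label{eq: tower}
\E_{\leq i-1}\to\E_{\leq i}\to N_i[-d_i]\to\E_{\leq i-1}[1].
\end{equation}
Conversely, let $\E'$ and $\E''$ be elementary. By Theorem \ref{thm: Block}, an extension of $\E''$ by $\E'$ in $D^b(X)$ is isomorphic to the cone of a closed morphism $\E''[-1]\to\E'$. This cone is elementary, and its constituents are those of $\E'$ followed by those of $\E''$. We can therefore construct elementary modules by taking extensions in $D^b(X)$, and Morse polynomials add under this operation.

\begin{defi}
A \emph{truncated resolution} of a line bundle $N$ is a cohesive module $\E$ with a morphism $\E\to N$ whose cone belongs to $D^{\leq-n-2}(X)$.
\end{defi}

Such a cone has no hypercohomology in degrees $\geq-1$. Hence $H^q(X,\E)=H^q(X,N)$ for all $q\geq0$.

\begin{eg}\label{eg: rank one}
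Let $X$ be the blow-up of $\mathbb P^2$ at a point, with exceptional curve $E$ and line class $H$, and let $L=\OO(E)$. Then $\hh^0(L)=0$. If $F=aH-bE$ and $G=F-E$ are nef, then $b\geq0$ and $a\geq b+1$. Hence $F^2\geq 2b+1\geq1$. Thus modules of rank one do not compute the infimum in \eqref{eq: main weak}.
\end{eg}

\section{Cohomology on divisors}\label{section: divisors}

We fix a very ample line bundle $A$ such that
\begin{equation}\label{eq: choice of A}
H^j(X,A^a)=0\qquad\text{for all }j>0\text{ and }a\geq1.
\end{equation}
We write $\deg A$ for its top self-intersection number. By Riemann--Roch,
\begin{equation}\label{eq: RR for A}
n!\,h^0(A^a)=a^n\deg A+O(a^{n-1}).
\end{equation}
In particular $h^0(A^a)/a^n$ lies between two positive constants for $a\geq1$.

We also write $L=B_1\otimes B_2^{-1}$ with $B_1$ and $B_2$ very ample, and we put $\mathcal B=\{A,B_1,B_2\}$. The letter $C$ denotes constants which depend only on these data and may change from line to line.

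A \emph{word of length $\leq m$} is a tensor product of at most $m$ elements of $\mathcal B$ or their inverses. A \emph{complete intersection of codimension $j$} is a scheme $Z=H_1\cap\dots\cap H_j$ of dimension $n-j$, where each $H_i$ belongs to $|B|$ for some $B\in\mathcal B$. For $j=0$ this means $Z=X$.

The divisors which arise in Section \ref{section: generation} need not be general or even reduced. We therefore need an estimate that holds for all of them.

\begin{lemma}\label{lemma: divisors}
Let $m\geq1$, let $N$ be a word of length $\leq m$, and let $Z$ be a complete intersection of codimension $j\leq n$.
\begin{enumerate}
\item We have $\|N|_Z\|\leq Cm^{n-j}$.
\item Suppose that $j<n$ and $1\leq a\leq m$. If $D\in|A^a|$ and $\dim(Z\cap D)=n-j-1$, then $\|N|_{Z\cap D}\|\leq Ca\,m^{n-j-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Y$ be $Z$ or $Z\cap D$, and suppose that $\dim Y>0$. Both schemes are Cohen--Macaulay. For $B\in\mathcal B$, a general $H\in|B|$ contains no component of $Y$ or of $Z$. For every line bundle $N'$ we then have an exact sequence
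\begin{equation}\label{eq: restriction}
0\to (N'\otimes B^{-1})|_Y\to N'|_Y\to N'|_{Y\cap H}\to0.
\end{equation}
Removing the factors of $N$ one at a time, we obtain
\begin{equation}\label{eq: induction}
\|N|_Y\|\leq\|\OO_Y\|+m\max_{N',H}\|N'|_{Y\cap H}\|,
\end{equation}
where $N'$ runs over the words of length $\leq m$, and $H$ runs over the chosen divisors.

We prove Part 1 by downward induction on $j$. For $j=n$, the length of $Z$ is one of finitely many intersection numbers. For $j<n$, the Koszul resolution of $\OO_Z$ shows that $\|\OO_Z\|\leq C$, and \eqref{eq: induction} gives the induction step.

We prove Part 2 in the same way. For $j=n-1$, the length of $Z\cap D$ is at most $Ca$. For $j<n-1$, the sequence
$$
0\to A^{-a}|_Z\to\OO_Z\to\OO_{Z\cap D}\to0
$$
and Part 1 give $\|\OO_{Z\cap D}\|\leq Ca^{n-j}\leq Ca\,m^{n-j-1}$. Again \eqref{eq: induction} gives the induction step.
\end{proof}

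\begin{coro}\label{coro: estimates}
For all $k\geq1$ we have
\begin{gather}
\|L^k\|\leq Ck^n,\qquad |h^q(L^{k+1})-h^q(L^k)|\leq Ck^{n-1},\label{eq: Lipschitz}\\
\|L^k|_D\|\leq Ca\,k^{n-1}\qquad\text{for every }D\in|A^a|\text{ with }1\leq a\leq k.\label{eq: any divisor}
\end{gather}
For fixed $b\geq1$ and $D\in|A^b|$, there is a constant $C_b$ such that
\begin{equation}\label{eq: fixed divisor}
\|L^k|_D\|\leq C_bk^{n-1},\qquad\|A^a|_D\|\leq C_ba^{n-1}\qquad\text{for all }k,a\geq1.
\end{equation}
\end{coro}
\begin{proof}
The bundle $L^k$ is a word of length $\leq2k$. Hence \eqref{eq: Lipschitz} follows from Part 1 of Lemma \ref{lemma: divisors} and \eqref{eq: restriction}. The other estimates follow from Part 2 with $Z=X$ and $m=2k$, $m=\max(2k,b)$, and $m=\max(a,b)$, respectively.
\end{proof}

\section{Morse inequalities for elementary cohesive modules}\label{section: inequalities}

\subsection{Reduction modulo $p$}
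Any finite collection of subvarieties, line bundles, perfect complexes and exact triangles on $X$ can be defined over a finitely generated subring $\Lambda\subset\mathbb C$. For perfect complexes and their morphisms this is \cite[Proposition 3.20]{TT}. After enlarging $\Lambda$, we may assume that the models of smooth varieties are smooth over $\Lambda$, and that the models of ample line bundles are relatively ample.

For all but finitely many primes $p$, the ring $\Lambda$ has a maximal ideal of residue characteristic $p$. We choose one, and we use the subscript $p$ for the corresponding fibers.

\begin{lemma}\label{lemma: rank one}
Let $N$ be a line bundle on $X$, and let $G$ be an ample $\mathbb Q$-divisor such that $F=N+G$ is ample. Let $\varphi$ be a Morse functional. For $\Lambda$ sufficiently large, we have
\begin{equation}
\varphi(P(N_p^m))\leq\frac{m^n}{n!}\,\varphi\big((F+tG)^n\big)+O(m^{n-1})
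\end{equation}
for all $m\geq m_0$. Both $m_0$ and the implied constant are independent of $p$.
\end{lemma}
\begin{proof}
Choose $s\geq1$ such that $G'=\OO(sG)$ is a very ample line bundle, and put $F'=N^s\otimes G'$. By Bertini's theorem there is a smooth flag
$$
X=Y_0\supset Y_1\supset\dots\supset Y_n\supset Y_{n+1}=\emptyset,
$$
where $Y_{j+1}$ is cut out on $Y_j$ by a section of $G'$. We include these data in the model.

Write $m=su+v$ with $0\leq v<s$, and put $T=N^v\otimes (F')^u$. Then $N^m=T\otimes(G')^{-u}$. On every fiber we have exact triangles
$$
(T\otimes (G')^{-i})|_{Y_{j+1}}[-1]\to (T\otimes(G')^{-i-1})|_{Y_j}\to (T\otimes(G')^{-i})|_{Y_j}\xrightarrow{+1}.
$$
By induction on $i$ and Pascal's rule, $N^m_p$ is an iterated extension of the objects $T_p|_{Y_{j,p}}[-j]$, $0\leq j\leq n$, in which the $j$th object occurs $\binom uj$ times.

There are only finitely many values of $v$. By Serre vanishing over $\Lambda$ and base change, there is a $u_0$ independent of $p$ such that $T_p|_{Y_{j,p}}$ has no higher cohomology for $u\geq u_0$. Its space of sections then has dimension $\chi(Y_j,T)$. Lemma \ref{lemma: functional} gives
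$$
\varphi(P(N_p^m))\leq\varphi\Big(\sum_{j=0}^n\binom uj\chi(Y_j,T)\,t^j\Big).
$$
The polynomial on the right is independent of $p$. By asymptotic Riemann--Roch, it equals
$$
\sum_{j=0}^n\frac{(su)^n}{j!\,(n-j)!}\,(F^{n-j}\cdot G^j)\,t^j+O(u^{n-1})
=\frac{m^n}{n!}(F+tG)^n+O(m^{n-1}).\qedhere
$$
\end{proof}

\subsection{The inequalities}

\begin{thm}\label{thm: Morse}
Let $k\geq1$, and let $\E\to L^k$ be an elementary truncated resolution. For every Morse functional $\varphi$ of degree $q\geq0$ we have
\begin{equation}\label{eq: Morse}
\limsup_{m\to\infty}\frac{n!}{m^n}\,\varphi(P(L^m))\leq\frac{\varphi(M(\E))}{k^n}.
\end{equation}
\end{thm}
\begin{proof}
We may replace $(F_i,G_i)$ by $(F_i+\epsilon A,G_i+\epsilon A)$ for a rational $\epsilon>0$, and let $\epsilon\to0$ in the resulting inequality. So we assume that all $F_i$ and $G_i$ are ample.

Let $K$ be the cone of $\E\to L^k$. Since $X$ is smooth and projective, $K$ is represented by a bounded complex of vector bundles in degrees $\leq-n-2$. We choose $\Lambda$ so that this complex, the triangle $\E\to L^k\to K\to\E[1]$, and the triangles \eqref{eq: tower} are defined over $\Lambda$. We also require that Lemma \ref{lemma: rank one} hold for each $N_i$.

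Let $\Fr$ be the absolute Frobenius morphism of $X_p$. The derived pull-back $\Fr^*$ preserves exact triangles of perfect complexes, and it sends a line bundle to its $p$th power. The complex $\Fr^*K_p$ lies in degrees $\leq-n-2$, so it has no hypercohomology in degrees $\geq-1$. Therefore
\begin{equation}\label{eq: Frobenius resolution}
h^j(\Fr^*\E_p)=h^j(L_p^{kp})\qquad\text{for all }j\geq0.
\end{equation}
Moreover $\Fr^*\E_p$ is an iterated extension of the objects $N_{i,p}^p[-d_i]$.

Each map $Q\mapsto\varphi(t^{d_i}Q)$ is again a Morse functional. Hence Lemma \ref{lemma: functional}, \eqref{eq: Frobenius resolution} and Lemma \ref{lemma: rank one} give, for all large primes $p$,
\begin{equation}\label{eq: at primes}
\begin{split}
\varphi(P(L^{kp}))&\leq\varphi(P(L_p^{kp}))=\varphi(P(\Fr^*\E_p))\\
&\leq\sum_i\varphi\big(t^{d_i}P(N_{i,p}^p)\big)
\leq\frac{p^n}{n!}\,\varphi(M(\E))+O(p^{n-1}).
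\end{split}
\end{equation}
The first term is computed on the complex manifold $X$.

For a large integer $m$, let $p$ be the largest prime with $kp\leq m$. The prime number theorem gives $m-kp=o(m)$. By \eqref{eq: Lipschitz},
$$
\varphi(P(L^m))=\varphi(P(L^{kp}))+o(m^n).
$$
Together with \eqref{eq: at primes}, this proves \eqref{eq: Morse}.
\end{proof}

\section{Free generators of cohomology}\label{section: generation}

\subsection{A lemma on bilinear maps}
Let $R\times V\to W$, $(g,v)\mapsto gv$, be a bilinear map of finite dimensional complex vector spaces, with $R\neq0$. For $v=(v_1,\dots,v_r)\in V^r$ we define
$$
\mu_v:R^r\to W,\qquad \mu_v(g_1,\dots,g_r)=\sum_ig_iv_i.
$$

\begin{lemma}\label{lemma: linear algebra}
Let $r\geq0$ be the largest integer such that $\mu_v$ is injective for some $v\in V^r$. Then there is a nonzero $g\in R$ such that
\begin{equation}\label{eq: linear algebra}
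\dim W-r\dim R\leq\dim(W/gV)+\dim R.
\end{equation}
\end{lemma}
\begin{proof}
Choose $v\in V^{r+1}$ such that $\mu_v$ has the largest possible rank $\rho$. By the definition of $r$, there is a nonzero $x=(g_1,\dots,g_{r+1})\in\ker\mu_v$.

We claim that $\mu_w(x)\in\im\mu_v$ for every $w\in V^{r+1}$. Suppose that this fails for some $w$. Choose $x_1,\dots,x_\rho$ whose images under $\mu_v$ form a basis of $\im\mu_v$. The vectors
$$
\mu_{v+\tau w}(x_1),\ \dots,\ \mu_{v+\tau w}(x_\rho),\ \mu_w(x)
$$
are linearly independent for $\tau=0$, and hence for small $\tau\neq0$. Since $\mu_w(x)=\tau^{-1}\mu_{v+\tau w}(x)$, they all belong to $\im\mu_{v+\tau w}$. This contradicts the choice of $\rho$, and the claim follows.

Let $g=g_i$ be a nonzero entry of $x$. We apply the claim to the vectors $w$ supported in the $i$th position, and we get $gV\subset\im\mu_v$. Hence $\dim gV\leq(r+1)\dim R$, which is \eqref{eq: linear algebra}.
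\end{proof}

\subsection{Generators at dyadic scales}
For $k\geq2$, let $S_k$ be the set of powers of two $a$ with $1\leq a\leq k$.

\begin{prop}\label{prop: generators}
Let $k\geq2$ and $0\leq q\leq n$. There exist integers $r_{q,a}\geq0$ for $a\in S_k$, and classes
$$
\alpha_{q,a,i}\in H^q(X,L^k\otimes A^{-a}),\qquad1\leq i\leq r_{q,a},
$$
with the following properties.
\begin{enumerate}
\item Multiplication by these classes defines an injective map
$$
\bigoplus_{a\in S_k}H^0(X,A^a)^{\oplus r_{q,a}}\to H^q(X,L^k).
$$
\item For $a\in S_k$, let $I_a$ be the image of the summands with index $\geq a$. Then $\codim I_a\leq Ca\,k^{n-1}$.
\item For $a\in S_k$ we have $r_{q,a}\,a^{n-1}\leq Ck^{n-1}$.
\end{enumerate}
\end{prop}
\begin{proof}
We choose the classes in decreasing order of $a$. For the largest $a\in S_k$ we put $I_{2a}=0$. Since $2a>k$, the bound $\codim I_{2a}\leq C(2a)k^{n-1}$ holds by \eqref{eq: Lipschitz}.

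Suppose that $I_{2a}$ has been constructed. We apply Lemma \ref{lemma: linear algebra} to the multiplication map with
$$
R=H^0(X,A^a),\qquad V=H^q(X,L^k\otimes A^{-a}),\qquad W=H^q(X,L^k)/I_{2a}.
$$
Let $r_{q,a}$ be the integer $r$ of the lemma, and let the $\alpha_{q,a,i}$ be the entries of a vector $v\in V^r$ with $\mu_v$ injective. The new summands are independent modulo $I_{2a}$, so Part 1 holds at each step.

Let $g\in R$ be the nonzero section given by the lemma, and let $D\in|A^a|$ be its divisor. The sequence
$$
H^q(X,L^k\otimes A^{-a})\xrightarrow{\ g\ }H^q(X,L^k)\to H^q(D,L^k|_D)
$$
is exact. By \eqref{eq: any divisor} we get $\dim(W/gV)\leq Ca\,k^{n-1}$. We also have $\dim R\leq Ca^n\leq Ca\,k^{n-1}$. The left side of \eqref{eq: linear algebra} is $\codim I_a$, so Part 2 follows. This estimate does not use the bound on $\codim I_{2a}$, so the constant is the same at every step.

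Finally,
$$
r_{q,a}\,h^0(A^a)\leq\codim I_{2a}\leq Ca\,k^{n-1}.
$$
Since $h^0(A^a)\geq a^n/C$, we obtain Part 3.
\end{proof}

The set $S_k$ has $O(\log k)$ elements. Hence Part 3 gives
\begin{equation}\label{eq: total error}
\sum_{q=0}^n\sum_{a\in S_k}r_{q,a}\,a^{n-1}\leq Ck^{n-1}\log k.
\end{equation}

\section{A converse to the Morse inequalities}\label{section: converse}

\subsection{Complexes with small cohomology}
The classes of Proposition \ref{prop: generators} account for almost all of the cohomology of $L^k$. The next lemma will resolve the remainder by a small number of negative line bundles.

\begin{lemma}\label{lemma: diagonal}
There are positive integers $b_0,\dots,b_l$ and a constant $C$, depending only on $X$ and $A$, with the following property. For every $K\in D^b(X)$ with cohomology sheaves in degrees $\leq n$, there are a definite cohesive module $\E'$ and a morphism $\E'\to K$ whose cone belongs to $D^{\leq-n-2}(X)$, such that
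\begin{equation}\label{eq: diagonal}
\sum_qM_q(\E')\leq C\sum_{j=0}^l\|K\otimes A^{-b_j}\|.
\end{equation}
\end{lemma}
\begin{proof}
Put $l=3n+1$. Since $A\boxtimes A$ is ample, there is an exact sequence of coherent sheaves on $X\times X$
$$
0\to \mathcal W\to \mathcal D_l\to\dots\to \mathcal D_0\to\OO_\Delta\to0,\qquad
\mathcal D_j=(A^{-b_j}\boxtimes A^{-b_j})^{\oplus s_j},
$$
with $b_j\geq1$. Let $\mathcal D$ be the complex with $\mathcal D_j$ in degree $-j$. The cone of $\mathcal D\to\OO_\Delta$ is $\mathcal W[l+1]$.

For a complex $\mathcal G$ on $X\times X$, we put
$$
\Phi_{\mathcal G}(K)=R\mathrm{pr}_{2*}(\mathcal G\otimes^{\mathbf L}\mathrm{pr}_1^*K).
$$
We obtain a morphism $\Phi_{\mathcal D}(K)\to\Phi_{\OO_\Delta}(K)=K$ with cone $\Phi_{\mathcal W}(K)[l+1]$. The complex $\Phi_{\mathcal W}(K)$ lies in degrees $\leq2n$, so this cone lies in degrees $\leq 2n-l-1=-n-2$.

The complex $\Phi_{\mathcal D}(K)$ is an iterated extension of the objects
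$$
\Phi_{\mathcal D_j}(K)[j]=\big(R\Gamma(X,K\otimes A^{-b_j})\otimes_{\mathbb C}A^{-b_j}\big)^{\oplus s_j}[j].
$$
The $j$th object is a direct sum of $s_j\|K\otimes A^{-b_j}\|$ shifts of $A^{-b_j}$. Hence $\Phi_{\mathcal D}(K)$ is represented by a definite cohesive module $\E'$. Each shift of $A^{-b_j}$ contributes $b_j^n\deg A$ to exactly one Morse number, and \eqref{eq: diagonal} follows.
\end{proof}

\subsection{Construction of the resolutions}

\begin{thm}\label{thm: converse}
For every $k\geq2$ there is a definite truncated resolution $\E_k\to L^k$, whose constituents are shifts of powers of $A$, such that
\begin{equation}\label{eq: converse}
\sum_{q\in\mathbb Z}\big|M_q(\E_k)-n!\,h^q(L^k)\big|\leq Ck^{n-1}\log k.
\end{equation}
\end{thm}
\begin{proof}
In $D^b(X)$ we have $\Hom(A^a[-q],L^k)=H^q(X,L^k\otimes A^{-a})$. So the classes of Proposition \ref{prop: generators} define a morphism
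$$
\alpha:\mathcal P\to L^k,\qquad\mathcal P=\bigoplus_{q=0}^n\bigoplus_{a\in S_k}A^a[-q]^{\oplus r_{q,a}}.
$$
We regard $\mathcal P$ as a definite cohesive module. By \eqref{eq: choice of A},
$$
H^q(X,\mathcal P)=\bigoplus_{a\in S_k}H^0(X,A^a)^{\oplus r_{q,a}}.
$$
Up to sign, $\alpha$ induces on this space the map in Part 1 of Proposition \ref{prop: generators}. Thus $\alpha$ is injective on hypercohomology in every degree.

Let $K$ be the cone of $\alpha$. Its cohomology sheaves lie in degrees $\leq n$. Part 2 of Proposition \ref{prop: generators}, with $a=1$, gives
\begin{equation}\label{eq: cone small}
\|K\|=\sum_q\big|h^q(L^k)-h^q(\mathcal P)\big|\leq Ck^{n-1}.
\end{equation}
We have $M_q(\mathcal P)=\sum_ar_{q,a}\,a^n\deg A$. Combining \eqref{eq: RR for A}, \eqref{eq: total error} and \eqref{eq: cone small}, we get
\begin{equation}\label{eq: main part}
\sum_q\big|M_q(\mathcal P)-n!\,h^q(L^k)\big|\leq Ck^{n-1}\log k.
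\end{equation}

Next we estimate the twists of $K$ which occur in Lemma \ref{lemma: diagonal}. Let $b$ be one of the integers $b_j$, and fix $D\in|A^b|$. We have exact triangles
\begin{gather*}
K\otimes A^{-b}\to K\to K\otimes^{\mathbf L}\OO_D\xrightarrow{+1},\\
\mathcal P|_D\to L^k|_D\to K\otimes^{\mathbf L}\OO_D\xrightarrow{+1}.
\end{gather*}
By \eqref{eq: cone small}, \eqref{eq: fixed divisor} and \eqref{eq: total error}, they give
$$
\|K\otimes A^{-b}\|\leq\|K\|+\|L^k|_D\|+\sum_{q,a}r_{q,a}\,\|A^a|_D\|\leq Ck^{n-1}\log k.
$$
Lemma \ref{lemma: diagonal} now provides a definite module $\E'$ and a morphism $u:\E'\to K$, with cone in $D^{\leq-n-2}(X)$, such that
\begin{equation}\label{eq: remainder}
\sum_qM_q(\E')\leq Ck^{n-1}\log k.
\end{equation}

Let $\E_k$ be the extension of $\E'$ by $\mathcal P$ defined by the composition
$$
\E'\xrightarrow{\ u\ }K\to\mathcal P[1].
$$
It is definite, and $M(\E_k)=M(\mathcal P)+M(\E')$. The octahedral axiom, applied to this composition, gives an exact triangle
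$$
\E_k\to L^k\to\operatorname{Cone}(u)\to\E_k[1].
$$
Hence $\E_k$ is a truncated resolution of $L^k$. Morse numbers are nonnegative, so \eqref{eq: converse} follows from \eqref{eq: main part} and \eqref{eq: remainder}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Let $\varphi$ be a Morse functional of degree $q\geq0$. Theorem \ref{thm: Morse} and Theorem \ref{thm: converse} give
\begin{equation}\label{eq: chain}
\begin{split}
\limsup_{m\to\infty}\frac{n!}{m^n}\varphi(P(L^m))
&\leq\inf_{k,\E}\frac{\varphi(M(\E))}{k^n}\\
&\leq\liminf_{k\to\infty}\frac{\varphi(M(\E_k))}{k^n}
=\liminf_{k\to\infty}\frac{n!}{k^n}\varphi(P(L^k)).
\end{split}
\end{equation}
Hence equality holds throughout. For $\varphi(Q)=Q_q$ we obtain \eqref{eq: main weak}, and we also see that $n!\,h^q(L^m)/m^n$ converges to $\hh^q(L)$. For $\varphi(Q)=Q_{\geq q}$, the first term of \eqref{eq: chain} is therefore the left side of \eqref{eq: main strong}, and that formula follows. Finally, \eqref{eq: main error} is \eqref{eq: converse}, and it shows that $k^{-n}\varphi(M(\E_k))$ converges to the infimum for every $\varphi$.
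\end{proof}

\begin{rmk}
The proof shows in passing that the upper limit defining $\hh^q(L)$ is a limit. This question goes back to \cite{Kur}; see \cite{Li} for a recent discussion.
\end{rmk}

\subsection{Fujita approximation in higher degree}
The rank of $\E_k$ may grow with $k$. However, a bounded number of its constituents already carry almost all of the cohomology.

\begin{coro}\label{coro: Fujita}
Let $0\leq q\leq n$ and $0<\epsilon\leq1/2$. For every sufficiently large $k$, there exist $r\leq C\epsilon^{-n}$ classes
$$
\alpha_i\in H^q(X,L^k\otimes A^{-a_i}),\qquad \epsilon k\leq a_i\leq k,
$$
such that the map
$$
\bigoplus_{i=1}^rH^0(X,A^{a_i})\to H^q(X,L^k),\qquad(g_i)\mapsto\sum_ig_i\alpha_i,
$$
is injective and has cokernel of dimension at most $C\epsilon k^n$. Moreover
\begin{equation}\label{eq: Fujita}
\Big|\,\hh^q(L)-\sum_{i=1}^r\Big(\frac{a_i}{k}\Big)^n\deg A\,\Big|\leq C\epsilon.
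\end{equation}
\end{coro}
\begin{proof}
Assume that $\epsilon k\geq1$. In Proposition \ref{prop: generators}, we keep the classes with $a\geq\epsilon k$. There is such an $a\in S_k$, and the smallest one satisfies $a<2\epsilon k$. So Parts 1 and 2 give the injectivity and the bound on the cokernel. By Part 3, the number of classes is at most
$$
C\sum_{a\in S_k,\ a\geq\epsilon k}(k/a)^{n-1}\leq C\epsilon^{-n}.
$$
By \eqref{eq: RR for A} and \eqref{eq: total error}, the sum in \eqref{eq: Fujita} differs from $n!\,h^q(L^k)/k^n$ by at most $C\epsilon+Ck^{-1}\log k$. Since $n!\,h^q(L^k)/k^n$ converges to $\hh^q(L)$, we get \eqref{eq: Fujita} for large $k$.
\end{proof}

\end{document}
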